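\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\CC}{\mathbb C}
\newcommand{\mm}{\mathbf m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\partial}

\title{Katz's reduction and the irreducibility of Schlesinger's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the Galois groupoid of Schlesinger's equation for every
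indivisible spectral type with generic exponents. Either all solutions are
constant, or the groupoid is the full symplectic one and the general solution
is irreducible in the sense of Nishioka and Umemura. Katz's reduction decides
between the two cases.
\end{abstract}
\maketitle

\section{Introduction}
Schlesinger \cite{Sc} shows that the Fuchsian system
\begin{equation}\label{eq:F}
 \frac{du}{dx}=A(x)u,\qquad A(x)=\sum_{j=1}^k\frac{A_j}{x-t_j},\qquad
 A_1+\dots+A_k=0,
\end{equation}
with $A_j\in M(n,\CC)$ keeps its monodromy when the pole $t=t_1$ moves and
\begin{equation}\label{eq:S}
 \frac{dA_j}{dt}=\frac{[A_1,A_j]}{t-t_j}\qquad(j=2,\dots,k).
\end{equation}
Here $t_2,\dots,t_k$ are fixed distinct complex numbers.

Let $A_j$ be diagonalizable with eigenvalues $\xi_{j,\nu}$, the
\textsl{exponents}, of multiplicities $m_{j,1}\ge m_{j,2}\ge\cdots$.
The tuple $\mm=(m_{j,\nu})$ of $k$ partitions of $n$ is the
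\textsl{spectral type}. Throughout we assume that $\mm$ is
\textsl{indivisible}, that is, $\gcd(m_{j,\nu})=1$. We also assume that the
exponents are \textsl{generic}, that is, the Fuchs relation
$\sum m_{j,\nu}\xi_{j,\nu}=0$ generates all their algebraic relations over
$\mathbb Q(t_2,\dots,t_k)$.

Let $Y$ be the variety of tuples $(A_1,\dots,A_k)$ with these conjugacy classes
and sum zero. Taking traces on an invariant subspace shows that all such tuples
are irreducible. Hence $X:=Y/PGL(n,\CC)$ is a smooth affine symplectic variety
of dimension
\begin{equation}\label{eq:d}
 2d=(k-2)n^2-\sum_{j,\nu}m_{j,\nu}^2+2.
\end{equation}
We suppose that $d\ge1$ and that $X$ is not empty (see \cite{CB} for a
criterion). Then \eqref{eq:S} is a system of order $2d$ on $X$. It is given by
the vector field $\p+V$, where $\p=\p/\p t$ and $V$ is the Hamiltonian vector
field of
\[
 H=\sum_{j=2}^k\frac{\tr A_1A_j}{t-t_j}.
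\]
The type $11,11,11,11$ gives the sixth Painlev\'e equation. Other types give
the Garnier systems and further higher order Painlev\'e systems
(cf.~\cite{Sa} and Example~\ref{ex}).

Painlev\'e's problem of \textsl{irreducibility} asks whether such an equation
defines new functions, or whether it can be solved by linear equations, abelian
functions and equations of lower order. Nishioka \cite{Ni} and Umemura
\cite{Um} prove the irreducibility of the first Painlev\'e equation, and
Watanabe \cite{Wa} treats the sixth. A finer problem is to compute the
\textsl{Galois groupoid} of Malgrange \cite{Ma}, which records the algebraic
differential equations satisfied by the flow as a function of the initial
values. Casale \cite{Ca} does this for the first Painlev\'e equation, Cantat and
Loray \cite{CL} for the sixth, and Casale and Davy \cite{CD} for the others with
very general parameters. All these equations have order two. In higher order,
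reductions of \eqref{eq:S} for special monodromy are described in \cite{DM}.
We know of no type with $d\ge2$, not even the Garnier system in two variables,
for which irreducibility or maximality of the groupoid has been proved.

The answer must depend on $\mm$. Oshima \cite[\S3]{O1} shows that Katz's middle
convolution \cite{Kz} acts on a system of Okubo normal form by adding a scalar
to its matrix. He deduces that Yokoyama's extension, which creates a new pole
and an Okubo matrix with a quadratic relation, is composed of Katz's operations
and a M\"obius transformation. As he points out, it therefore preserves the
deformation equation (cf.~\cite{HF}). So a pole with non-scalar residue may
contribute nothing to \eqref{eq:S}.

We show that this is the only obstruction. The shift of the Okubo matrix
singles out the \textsl{essential} poles (cf.~Definition~\ref{def:ess}).
If $t_1$ is not essential, every solution on $X$ is constant
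(cf.~Proposition~\ref{prop:H}). If it is essential, the Galois groupoid is the
full symplectic groupoid (cf.~Theorem~\ref{thm:main}). In that case a generic
solution has transcendence degree $0$ or $2d$ over every differential field
containing $\CC(t)$, and so it is irreducible (cf.~Theorem~\ref{thm:min} and
Corollary~\ref{cor:irr}).

For the proof we replace $\xi$ by $\xi/\hbar$ and expand around the integrable
limit $\hbar=0$, which goes back to Garnier (cf.~\cite{Ta}). The periods of a
formal solution of \eqref{eq:F} are formal first integrals, a fact familiar in
WKB analysis (cf.~\cite{BM}). We use them to identify the variational equation
with the Gauss--Manin connection of the spectral curves. As in \cite{Ca} and
\cite{CL}, an invariant affine structure then has to be excluded. We show that
it would have poles, whereas \eqref{eq:S} has no invariant hypersurface.

\section{Katz's reduction}
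We recall the shift of \cite{O1} in the form we need. Its symplectic
interpretation is the duality of Harnad \cite{Ha}.

Since $d\ge1$, we have $n\ge2$ and $k\ge3$. By genericity no sum
$\xi_{1,\nu_1}+\dots+\xi_{k,\nu_k}$ vanishes. Put
\[
 \delta(\mm):=\sum_jm_{j,1}-(k-2)n,\qquad \lambda:=-\sum_j\xi_{j,1}\ne0,\qquad
 n_j:=n-m_{j,1}.
\]
Write $A_j-\xi_{j,1}=\beta_j\alpha_j$ with $\alpha_j:\CC^n\to\CC^{n_j}$
surjective and $\beta_j$ injective. The Okubo matrix
$\hat A:=(\alpha_i\beta_j)_{i,j}$ has size $2n-\delta(\mm)$. Since
$\sum\beta_j\alpha_j=\lambda$, it satisfies
\begin{equation}\label{eq:O}
 \hat A(\hat A-\lambda)=0,\qquad\rank\hat A=n,\qquad
 \hat A_{jj}\sim\bigoplus_{\nu\ge2}(\xi_{j,\nu}-\xi_{j,1})I_{m_{j,\nu}}.
\end{equation}
Conversely, we recover the tuple by factoring such a matrix through its image.
So $X$ is the set of solutions of \eqref{eq:O} modulo $\prod GL(n_j,\CC)$.

Both descriptions of $X$ are symplectic reductions of the space of pairs
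$(\alpha,\beta)$ by $GL(n,\CC)\times\prod GL(n_j,\CC)$, performed in opposite
orders. Hence the symplectic form of $X$ is induced by that of the conjugacy
class of $\hat A$. Up to a function of $t$ we also have
$H=\sum_{j\ge2}\tr(\hat A_{1j}\hat A_{j1})/(t-t_j)$.

The shift $\hat A\mapsto\hat A-\lambda$ preserves this form and this sum.
The new matrix has rank $n-\delta(\mm)$ and invertible diagonal blocks, so
$m_{j,1}\ge\delta(\mm)$. It satisfies \eqref{eq:O} for the data
\begin{equation}\label{eq:red}
\begin{aligned}
 m'_{j,1}&=m_{j,1}-\delta(\mm),&\xi'_{j,1}&=-\xi_{j,1},\\
 m'_{j,\nu}&=m_{j,\nu},&\xi'_{j,\nu}&=\xi_{j,\nu}-2\xi_{j,1}-\lambda
 \qquad(\nu\ge2).
\end{aligned}
\end{equation}
These substitutions are involutions with integer coefficients, so $\mm'$ is
indivisible and $\xi'$ is generic. We discard the parts equal to zero and reorder
the others. This proves the following.

\begin{lem}[cf.~\cite{HF}]\label{lem:shift}
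The Hamiltonian systems \eqref{eq:S} attached to $(\mm,\xi)$ and to
$(\mm',\xi')$ are isomorphic.
\end{lem}

\begin{defn}\label{def:ess}
The type $\mm$ is \textsl{basic} if $\delta(\mm)\le0$. If we repeat
\eqref{eq:red} as long as $\delta>0$, the rank decreases and we reach a basic
type $\mm^\flat$. We call $t_1$ \textsl{essential} if the first partition of
$\mm^\flat$ and at least three others have more than one part.
\end{defn}

By Lemma~\ref{lem:shift} we may assume in all proofs that $\mm$ is basic.

\begin{rem}\label{rem:D4}
Suppose that $t_1$ is essential, $\delta(\mm)=0$, and the $j$-th partition
consists of $w_j$ equal parts for every $j$. Then $\sum(1-1/w_j)=2$ with at least
four $w_j\ge2$. So $\mm$ is $11,11,11,11$, apart from scalar residues. This
applies to every basic type with $t_1$ essential and $d=1$, because then
$(k-2)n^2=\sum m_{j,\nu}^2\le n\sum m_{j,1}\le(k-2)n^2$.
\end{rem}

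\section{Spectral curves}
In this section $t$ is fixed. Put $\Delta(x)=\prod(x-t_j)$ and
$y_{j,\nu}=\Delta'(t_j)\xi_{j,\nu}$. Let $B$ be the affine space of polynomials
\[
 P=y^n+p_1(x)y^{n-1}+\dots+p_n(x),\qquad\deg p_l\le l(k-2),
\]
which vanish to order at least $m_{j,\nu}$ at each point $(t_j,y_{j,\nu})$.
Let $\vec B$ be its vector space of translations. A determinant vanishes at least
to the order of the corank, so we have a map
\[
 h:X\to B,\qquad(A_j)\mapsto\det\bigl(y-\Delta(x)A(x)\bigr).
\]
We regard $(x,y)$ as coordinates on the total space of $\cO_{\mathbb P^1}(k-2)$.
Blow up the points $(t_j,y_{j,\nu})$ and remove the strict transforms of the
fibres $x=t_j$. On the resulting surface $S$ the form $d\mu\wedge dx$, with
$\mu:=y/\Delta$, is symplectic. Let $\Sigma=\Sigma_P\subset S$ be the strict
transform of the curve $P=0$, and let $\omega$ be its dualizing sheaf.

\begin{lem}\label{lem:spec}
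{\rm i)} Every $\Sigma_P$ is a complete integral curve of arithmetic genus $d$,
and
\begin{equation}\label{eq:TB}
 \vec B\to H^0(\Sigma,\omega),\qquad
 \dot P\mapsto\dot\mu\,dx=-\frac{\dot P\,dx}{\Delta P_y}
\end{equation}
is an isomorphism.

{\rm ii)} The general $\Sigma_P$ is smooth and unramified over $t_1,\dots,t_k$.

{\rm iii)} The fibre $h^{-1}(P)$ is the space of torsion free sheaves $\cL$ of
rank one on $\Sigma_P$ with $H^0(\cL)=H^1(\cL)=0$. It is irreducible of dimension
$d$. In particular $X$ is irreducible. The line bundles form an open subset of
$X$, isomorphic to the complement of the theta divisor in the relative
$\Pic^{d-1}$ over $B$.
\end{lem}
\begin{proof}
i) Since $\sum_\nu m_{j,\nu}=n$, the multiplicity of $P$ at $(t_j,y_{j,\nu})$
and its intersection number there with the fibre both equal $m_{j,\nu}$. So
$\Sigma$ misses the removed curves and is complete. For a monic factor of $P$,
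let $m'_{j,\nu}$ be the multiplicity of the root $y_{j,\nu}$ at $x=t_j$. The
residue theorem for the trace of $\mu\,dx$ gives
$\sum m'_{j,\nu}\xi_{j,\nu}=0$. Hence $\mm'=\mm$, and $P$ is irreducible.

By adjunction the normal bundle of $\Sigma$ is $\omega$, and its degree is
$(k-2)n^2-\sum m_{j,\nu}^2=2d-2$. So the genus is $d$ and \eqref{eq:TB} is
well defined. It is injective because $\deg_y\dot P<n$. Moreover $\vec B$
contains $\Delta R$ whenever $R=\sum_{l\ge2}r_l(x)y^{n-l}$ satisfies
$\deg r_l\le l(k-2)-k$ and vanishes to order $m_{j,\nu}-1$ at the points
$(t_j,y_{j,\nu})$. Therefore
\[
 \dim\vec B\ge\sum_{l=2}^n\bigl(l(k-2)-k+1\bigr)
 -\sum_{j,\nu}\binom{m_{j,\nu}}2=d.
\]

ii) The dualizing sheaf of an integral Gorenstein curve of positive genus is
generated by its sections. By i), the curves $\Sigma_P$ thus have no base point.
Apply Bertini's theorem on $S$ and on the exceptional lines.

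iii) Near $x=t_j$ the functions on $S$ are generated by $x$, $y$ and
$\prod_\nu(y-y_{j,\nu})/(x-t_j)$. So the action of $y$ by $\Delta A$ extends to
them exactly when $\prod_\nu(A_j-\xi_{j,\nu})=0$. The vanishing of the cohomology
of $\cL$ means that $x_*\cL\simeq\CC^n\otimes\cO(-1)$. Hence direct image gives
the stated correspondence, also in families, as in \cite{Be}. The compactified
Jacobian of an integral curve on a smooth surface is irreducible \cite{AIK}, and
a general line bundle of degree $d-1$ has no section.
\end{proof}

\begin{prop}\label{prop:H}
The function $H$ is non-constant on $X$ if and only if $t_1$ is essential.
Thus if $t_1$ is not essential, all solutions of \eqref{eq:S} on $X$ are
constant.
\end{prop}
\begin{proof}
The coefficient $p_1$ is the same for all $P\in B$, since its values at the $k$
points $t_j$ are given. As $H$ is the residue of $\frac12\tr A(x)^2$ at $t_1$,
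it is an affine function on $B$. Its derivative along $\dot P$ is the residue of
$-\dot p_2/\Delta^2$ at $t_1$.

For $1\le l\le n$ let $\gamma_{j,l}$ be the least integer $\gamma$ with
$\sum_\nu\min\{m_{j,\nu},\gamma\}\ge l$. Suppose that $\dot P\in\vec B$ has
degree $n-l$ in $y$ and is exactly divisible by $(x-t_j)^\gamma$. Counting the
roots of the quotient on $x=t_j$ gives
$\sum_\nu\max\{m_{j,\nu}-\gamma,0\}\le n-l$, that is, $\gamma\ge\gamma_{j,l}$.
So the leading coefficient $\dot p_l$ lies in the space $E_l$ of multiples of
$\prod(x-t_j)^{\gamma_{j,l}}$ of degree at most $l(k-2)$. We have
\[
 \dim E_l=\max\{e_l,0\},\qquad e_l:=l(k-2)+1-\sum_j\gamma_{j,l}.
\]
The space $E_2\,dx^2/\Delta^2$ consists of the quadratic differentials whose only
poles are simple ones at points $t_j$ with non-scalar $A_j$. One of them has a
pole at $t_1$ if and only if $t_1$ is essential. It remains to show that in this
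case every element of $E_2$ occurs as $\dot p_2$.

From $\sum_l\gamma_{j,l}=\sum_\nu m_{j,\nu}(m_{j,\nu}+1)/2$ and $e_1=-1$ we get
$e_2+\dots+e_n=d=\dim\vec B$. So it suffices to prove $e_l\ge0$ for $l\ge2$
(compare \cite[Chapter~6]{O2}). For $\gamma=\gamma_{j,l}-1$ we have
$\gamma<m_{j,1}$ and
\[
 l-1\ge\sum_\nu\min\{m_{j,\nu},\gamma\}
 \ge\sum_\nu\frac{m_{j,\nu}\gamma}{m_{j,1}}=\frac{n\gamma}{m_{j,1}}.
\]
Since $\mm$ is basic, this gives $\sum_j(\gamma_{j,l}-1)\le(l-1)(k-2)$, that is,
$e_l\ge-1$. Equality forces $\delta(\mm)=0$ and $m_{j,\nu}=m_{j,1}$ for all $j$
and $\nu$. By Remark~\ref{rem:D4} we would then have $n=l=2$ and $e_2=1$, a
contradiction.
\end{proof}

From now on we assume that $t_1$ is essential. The argument with
correspondences in the next proof is of the kind used in \cite{CG}.

\begin{prop}\label{prop:mon}
Let $t$ be general. The monodromy group of $H^1(\Sigma_P,\CC)$ over the smooth
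members of $B$ is Zariski dense in $Sp(2d,\CC)$, and some hypersurface of $B$ has
a general member whose only singularity is one node. In particular the Jacobian
of a very general $\Sigma_P$ is simple.
\end{prop}
\begin{proof}
The monodromy representation is semisimple by \cite[4.2.6]{D1}. A family
acquiring one node on an irreducible curve contributes a non-trivial
transvection.

If $d=1$, we omit the scalar residues in Remark~\ref{rem:D4}. The square of the
difference of the eigenvalues of $A(x)$ is then
$\Delta^{-1}\bigl(b+\sum_{j=1}^4c_j/(x-t_j)\bigr)$. Here $b$ is a coordinate on
$B$, and the numbers $c_j=\Delta'(t_j)(\xi_{j,1}-\xi_{j,2})^2$ are general. The
sum has a non-degenerate critical point, which gives a node. A reductive subgroup
of $SL(2,\CC)$ containing a transvection is the whole group.

Let $d\ge2$. Consider a hypersurface of singular members, and let
$f:\tilde\Sigma\to S$ be the normalization of its general member. Contraction
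with the symplectic form sends tangent vectors of the hypersurface to holomorphic
forms on $\tilde\Sigma$ which vanish at the zeros of $df$. This is the map
\eqref{eq:TB}, so it is injective. Hence $\tilde\Sigma$ has genus exactly
$d-1\ge1$. Its canonical system has no base point, so $f$ is an immersion. The
member therefore has one node and no other singularity. As $B$ is simply
connected, the monodromy group is generated by transvections.

Let $Z$ be the variety of triples $(P,p,q)$ with $\Sigma_P$ smooth and
$p,q\in\Sigma_P$. Let $Z^0$ be the open subset where $p$ and $q$ lie over
$\CC\setminus\{t_j\}$ and impose independent conditions on $\vec B$. By
\eqref{eq:TB}, its complement in $\Sigma\times\Sigma$ consists of fibres of the
two projections, the diagonal and possibly the graph of a hyperelliptic
involution. These correspondences act on $H^1(\Sigma)$ by scalars.

Now $Z^0$ is open in a bundle of affine spaces over an open subset of $\CC^4$.
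So it is rational and $\Pic Z^0=0$. For a smooth compactification $\bar Z$ of
$Z$, the space $H^2(\bar Z,\mathbb Q)$ is thus spanned by divisors outside $Z^0$.
Every monodromy invariant class in $H^2(\Sigma\times\Sigma,\mathbb Q)$ comes from
$\bar Z$ \cite[4.1.1]{D1}. Hence only scalars commute with the monodromy, which
is therefore irreducible. In particular transvections do occur. An irreducible
subgroup of $Sp(2d,\CC)$ generated by transvections is Zariski dense
\cite[5.11]{D2}.
\end{proof}

\section{First integrals and invariant hypersurfaces}
Let $\hbar$ be an indeterminate and put
\[
 D:=\hbar\p+V.
\]
The substitution $A_j\mapsto A_j/\hbar$ identifies $D/\hbar$ with the equation
\eqref{eq:S} for the exponents $\xi/\hbar$.

As $t$ varies, the spaces $B$ form a variety $\mathcal B$ of dimension $d+1$.
Put $F=\CC(t)(X)$ and $F_0=\CC(\mathcal B)\subset F$. Choose a small ball
$U\subset\mathcal B$ over which the curves are as in Lemma~\ref{lem:spec}~ii).
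Let $L_0$ be the field of meromorphic functions on $U$. Let $L$ be that of the
family of tori $J=\Pic^{d-1}\Sigma$ over $U$. Then $L$ contains $F$ and $L_0$,
and $\p$ and $V$ act on $L$.

Fix a point of $U$. Let $\omega_1,\dots,\omega_d$ be the normalized holomorphic
forms on $\Sigma$ and $z_1,\dots,z_d$ the corresponding coordinates on $J$. Let
$\theta(z)$ be the theta function with divisor $\Theta=\{\cL\,;\,H^0(\cL)\ne0\}$.
From \eqref{eq:S} we have
\begin{equation}\label{eq:Lax}
 VA(x)=[M(x),A(x)],\qquad M(x):=-\frac{A_1}{x-t}.
\end{equation}
So $V$ is tangent to $J$. It moves the eigenline bundle with the velocity given
by the principal parts $\pm\xi_q/(x-t)$ at the points $q$ over $t$, where $\xi_q$
is the corresponding eigenvalue of $A_1$. Thus $V$ is the constant vector field
\begin{equation}\label{eq:V}
 V=\pm\sum_{a=1}^d\sum_{x(q)=t}\xi_q\frac{\omega_a}{dx}(q)\frac{\p}{\p z_a}.
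\end{equation}

Let $\cL\in J\setminus\Theta$. The isomorphism $x_*\cL\simeq\CC^n\otimes\cO(-1)$
and its dual give a row $\varphi^*$ of sections of $\cL(1)$ and a column
$\varphi$ of sections of $\omega\cL^{-1}(1)$. They are nowhere vanishing left and
right eigenvectors of $A(x)$, and $\varphi\varphi^*=\Pi\,dx$, where $\Pi(p)$ is
the eigenprojector for $\mu(p)$. Hence
\begin{equation}\label{eq:Sz}
 \frac{\varphi^*(p)\varphi(q)}{x(p)-x(q)}
\end{equation}
is a section of $\cL\boxtimes\omega\cL^{-1}$ whose only pole is a simple one on
the diagonal, with residue $1$. Such a section is unique. It is the Szeg\H o
kernel $\theta(z+p-q)/\theta(z)E(p,q)$, where $E$ is the prime form. We draw two
consequences.

\begin{lem}\label{lem:pole}
An invariant polynomial of degree at most $l$ in $A_1,\dots,A_k$ has a pole of
order at most $l$ along $\Theta$.
\end{lem}
\begin{proof}
The invariants are generated by the traces of words. Each $A_j$ is a combination
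of projectors $\Pi(q)$ with constant coefficients. By \eqref{eq:Sz} the function
$\theta(z)^l\tr\Pi(q_1)\cdots\Pi(q_l)$ is holomorphic in $z$.
\end{proof}

Secondly, Fay's identity \cite[Corollary~2.12]{Fa} takes the form
(cf.~\cite{Du})
\begin{equation}\label{eq:Fay}
 \frac{\tr\Pi(p)\Pi(q)}{(x(p)-x(q))^2}\,dx(p)dx(q)
 =W(p,q)+\sum_{a,b}\frac{\p^2\log\theta}{\p z_a\p z_b}\,\omega_a(p)\omega_b(q)
\end{equation}
with $W$ independent of $z$. The derivative of the eigenvalue at fixed $x$ and
$A_j$ is
\[
 \p\mu(p)=\frac{\tr\Pi(p)A_1}{(x(p)-t)^2}
 =\sum_{x(q)=t}\xi_q\frac{\tr\Pi(p)\Pi(q)}{(x(p)-t)^2}.
\]
By \eqref{eq:V} and \eqref{eq:Fay}, the form $\p\mu\,dx$ equals
$\pm\sum_aV(\p\log\theta/\p z_a)\,\omega_a$ plus a form independent of $z$.
For $f\in L_0$ we therefore have on $J$
\begin{equation}\label{eq:df}
 \p f=\pm VV_f\log\theta+\text{constant},\qquad
 V_f:=\sum_adf(\omega_a)\frac{\p}{\p z_a}.
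\end{equation}
Here $\omega_a$ is regarded as an element of $\vec B$ by \eqref{eq:TB}.

\begin{lem}\label{lem:key}
{\rm i)} Let $f,g\in L$ satisfy $Vf=0$ and $Vg+\p f\in L_0$. Then $g\in L_0$,
and $f$ depends only on $t$.

{\rm ii)} The field of constants of $D$ in $L((\hbar))$ is $\CC((\hbar))$.
\end{lem}
\begin{proof}
i) By Propositions~\ref{prop:H} and \ref{prop:mon}, a very general fibre $J$ is
simple and $V\ne0$ on it. On such a fibre no non-zero constant vector field is
tangent to a divisor, since the stabilizer of a divisor is finite. So $V$ raises
the order of every pole by exactly one. In particular $f$ has no pole on $J$, and
$f\in L_0$.

By \eqref{eq:df} the only possible pole of $Vg$ is one of order at most two along
$\Theta$. Hence $g\in H^0(J,\cO(\Theta))=\CC$, so $g\in L_0$ and $VV_f\log\theta$
is constant on $J$. The coefficient $V\theta\cdot V_f\theta$ of its double pole
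must then vanish on the irreducible divisor $\Theta$. This forces $V_f=0$, so
$df$ vanishes on $\vec B$.

ii) Suppose $D(f+\hbar g+\cdots)=0$. Then $Vf=0$ and $Vg+\p f=0$. By i) we have
$Vg=0$ and $f=f(t)$, so $f\in\CC$. Subtract $f$, divide by $\hbar$ and repeat.
\end{proof}

\begin{prop}\label{prop:div}
No hypersurface of $X$ defined over $\CC(t,\hbar)$ is invariant under $D$.
\end{prop}
\begin{proof}
Let $Z$ be the closure of such a hypersurface in
$X_{\CC(t)}\times\mathbb A^1_\hbar$, and let $Z_0$ be its fibre at $\hbar=0$.
The components of $Z_0$ are invariant under $V$, so they do not meet a very
general fibre of $h$. By Lemma~\ref{lem:spec}~iii) each is the whole inverse
image of a hypersurface of $B$. Hence a multiple of $Z_0$ is principal.
Restriction to $\hbar=0$ is an isomorphism of Picard groups, so a multiple of $Z$
is the divisor of some
\[
 Q=\sum Q_l\hbar^l\in\CC(t)[X][\hbar],\qquad Q_0\ne0.
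\]
Invariance means that $DQ=cQ$ with $c=\sum c_l\hbar^l\in\CC(t)[X][\hbar]$.

We claim that $c_l\in L_0$. Give $\hbar$ a general complex value. Let $\bar Y$ be
the normalization of the projective closure of $Y\subset M(n,\CC)^k$, and let $s$
be the equation of the hyperplane at infinity in a standard chart. The right hand
side of \eqref{eq:S} is quadratic, so $sD$ is regular on that chart and preserves
the ideal $(s)$. In characteristic zero a derivation extends to the normalization
\cite{Se}, and it preserves the minimal primes of any ideal that it preserves.
So $sD$ is tangent to every divisor at infinity of $\bar Y$, and $sc=sDQ/Q$ has no
pole there.

Thus for general $t$ the function $c$ is a section of $\cO(1)$ on $\bar Y$. It
satisfies an equation $c^N+a_1c^{N-1}+\dots+a_N=0$ in which $a_i$ is a polynomial
of degree at most $i$ in the $A_j$. By the Reynolds operator we may take the $a_i$
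invariant. Lemma~\ref{lem:pole} now gives $c|_J\in H^0(J,\cO(\Theta))=\CC$, which
proves the claim.

The function $Q_0$ has no zero on a general $J\setminus\Theta$. Hence
$Q_0\in L_0$ and $c_0=VQ_0/Q_0=0$. The remaining equations are
\[
 VQ_{l+1}+\p Q_l=c_1Q_l+\dots+c_{l+1}Q_0\qquad(l\ge0).
\]
By induction and Lemma~\ref{lem:key}~i), every $Q_l$ depends only on $t$.
So $Q$ is a unit over $\CC(t,\hbar)$, a contradiction.
\end{proof}

\section{Periods of formal solutions}
Put $T=\Der(F/\CC(t))$. It contains the subspace $T^v$ of vector fields tangent
to the fibres of $h$. In this section $\Sigma$ is the generic spectral curve,
over $F$, so that $T^v=H^1(\Sigma,\cO)$.

Let $\cH$ be the space of differentials of the second kind on $\Sigma$ modulo
exact ones. Taking the principal parts of local primitives gives a surjection
$\cH\to H^1(\Sigma,\cO)$, written $\eta\mapsto\bar\eta$, with kernel
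$H^0(\Sigma,\omega)$. We extend every derivation $w$ of $F$ to $F(\Sigma)$ by
$wx=0$. It then commutes with taking residues, and the Gauss--Manin connection is
$\nabla_w[f\,dx]=[(wf)\,dx]$.

\begin{prop}\label{prop:kappa}
There is an isomorphism $\kappa:T((\hbar))\to\cH((\hbar))$ of vector spaces over
$F((\hbar))$ such that $\nabla_D\kappa(w)=\kappa([D,w])$ and
\begin{equation}\label{eq:kappa}
 \kappa(w)=dh(w)+O(\hbar),\qquad
 \kappa^{-1}(\eta)=\pm\hbar^{-1}\bar\eta+O(1)\qquad(w\in T,\ \eta\in\cH).
\end{equation}
Here $dh(w)$ is regarded as a holomorphic form by \eqref{eq:TB}.
\end{prop}
\begin{proof}
Lift the generic point of $X$ to a point of $Y$ over a finite extension of
$\CC(X)$, and let $F'$ be the corresponding extension of $F$. Then \eqref{eq:Lax}
holds after adding to $M$ a matrix over $F'$. Since $\p A=\p_xM$, the operators
$\hbar\p_x-A$ and $D-M$ commute.

The eigenvalue $\mu$ of $A$ is simple. Normalize its eigenvector $\psi_0$ so that
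one coordinate is $1$. By recursion there are unique series
$\psi=\sum\psi_l\hbar^l$, normalized in the same way, and
$\sigma=\mu+\sum_{l\ge1}\sigma_l\hbar^l$ over $F'(\Sigma)$ with
\begin{equation}\label{eq:WKB}
 (\hbar\p_x-A)\psi=-\sigma\psi.
\end{equation}
The operator $D-M$ induces a linear map from the line spanned by $\psi$ to the
quotient by this line, and this map commutes with $\hbar\p_x-A$. If it were not
zero, its leading coefficient would make $\mu$ an eigenvalue of $A$ on the
quotient. Hence $(D-M)\psi=-\rho\psi$ for a scalar series $\rho$, and the
commutation gives
\begin{equation}\label{eq:exact}
 D\sigma=\hbar\p_x\rho.
\end{equation}

By \eqref{eq:exact} the residue of $\sigma\,dx$ at any point is a constant of $D$.
It is algebraic over $F((\hbar))$, and hence over $\CC((\hbar))$ by
Lemma~\ref{lem:key}~ii). So it is annihilated by every $w\in T$. The coefficients
of $(w\sigma)\,dx$ are therefore of the second kind, and we put
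\[
 \kappa(w):=[(w\sigma)\,dx].
\]
Another lift or normalization changes $\sigma$ by a term $\hbar\p_xf/f$, and
$w(\p_xf/f)=\p_x(wf/f)$. So $\kappa$ is independent of the choices and is defined
over $F((\hbar))$. Applying $w$ to \eqref{eq:exact} gives
$\nabla_D\kappa(w)=\kappa([D,w])$.

The constant term of $\kappa$ is $w\mapsto[(w\mu)\,dx]=dh(w)$. Its kernel is $T^v$
and its image is $H^0(\Sigma,\omega)$. To find the next term on $T^v$, write
$\psi_0=f\varphi$ in a local trivialization. Multiplying \eqref{eq:WKB} by
$\varphi^*$ we get
\[
 \sigma_1\,dx=-\frac{df}f-\frac{\varphi^*d\varphi}{\varphi^*\varphi}.
\]
In a local coordinate $s$, the description of \eqref{eq:Sz} shows that
$\varphi^*(s)\varphi(s')$ is a unit times $(x(s)-x(s'))/(s-s')$. (Over $\infty$
we use $1/x$ in place of $x$.) So the polar part of the last term does not depend
on $\cL$. For $w\in T^v$ the local primitives of $(w\sigma_1)\,dx$ thus have the
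principal parts of $-wf/f$.

The functions $f$ are local equations of a divisor of the eigenline bundle
$\omega^{-1}\cL(-1)$. So these principal parts represent $\pm w$ in
$H^1(\Sigma,\cO)$. It follows that $\kappa$ maps
$T[[\hbar]]+\hbar^{-1}T^v[[\hbar]]$ isomorphically onto $\cH[[\hbar]]$, and
that \eqref{eq:kappa} holds.
\end{proof}

\section{The Galois groupoid}
Let $R_r$ be the variety of $r$-jets of formal symplectic maps
$(\CC^{2d},0)\to X$. It is a principal bundle over $R_0=X$ under the group $G_r$
of $r$-jets of symplectic automorphisms of $(\CC^{2d},0)$. For $r\ge1$ this group
is an extension of $G_1=Sp(2d,\CC)$ by a unipotent group. Its Lie algebra is
$S^2\oplus\dots\oplus S^{r+1}$ with the truncated Poisson bracket, where $S^l$
denotes the homogeneous polynomials of degree $l$.

The vector field $\p+V$ lifts to $\CC\times R_r$. Over the differential field
$F$ the lift is a linear differential equation with values in $G_r$, the $r$-th
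variational equation. Suppose that $F$ has no constants other than $\CC$. Then a
maximal differential ideal of $F[R_r]$ defines an invariant torsor under a closed
subgroup $\Gamma_r\subset G_r$, the Galois group of this equation
\cite[Chapter~1]{PS}. Up to conjugacy, $\Gamma_{r+1}$ projects onto $\Gamma_r$.

\begin{thm}\label{thm:main}
Let $\mm$ be indivisible with $d\ge1$, let the exponents be generic, and let $t_1$
be essential. Then for every $r\ge0$ the lift of \eqref{eq:S} to $\CC\times R_r$
has no non-constant rational first integral, and $\Gamma_r=G_r$.
\end{thm}

In the terms of \cite{Ma} and \cite{Ca}, the transverse part of the Galois
groupoid consists of all symplectic transformations.

\begin{proof}
Let $C$ be the algebraic closure of $\CC(\hbar)$. The exponents $\xi/\hbar$ are
generic. So there is a field isomorphism $C\simeq\CC$ which fixes $t_2,\dots,t_k$
and sends $\xi/\hbar$ to $\xi$. It is therefore enough to prove the theorem for
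the derivation $D$ of the field $K=C(t)(X)$.

Let $\hat C\subset\hat F\subset\hat L$ be the fields of Puiseux series in $\hbar$
over $\CC$, $F$ and $L$, and embed $C$ in $\hat C$. By Lemma~\ref{lem:key}~ii) the
constants of $\hat L$ are $\hat C$, so those of $K$ are $C$. It remains to show
that $\Gamma_r=G_r$. For then $K(R_r)$ is a Picard--Vessiot field and has no new
constants.

First let $r=1$. By Proposition~\ref{prop:mon}, the periods of a basis of $\cH$
defined over $F_0$ generate a subfield of $L_0$ of transcendence degree $\dim G_1$
over $F_0$. They are constant on the fibres of $h$, so the degree over $F$ is the
same. Comparing coefficients shows that it is also the same over $\hat F$. Since
$\hat L$ has no new constants, the periods generate a Picard--Vessiot field for
$(\cH\otimes\hat F,\nabla_D)$. By Proposition~\ref{prop:kappa} the Galois group of
$(T\otimes\hat F,[D,\cdot\,])$ has dimension $\dim G_1$. Extending the base field
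can only shrink a Galois group. Hence this group and $\Gamma_1$ are both the full
symplectic group.

Next let $r=2$ and suppose $\Gamma_2\ne G_2$. The $G_1$-module $S^3$ is
irreducible, so $\Gamma_2\cap S^3=0$. Thus $\Gamma_2$ is a Levi subgroup, and we
may assume that it is the group $G_1$ of linear maps. The invariant torsor is then
an invariant rational section of $R_2/G_1$. Such a section is an affine connection
$\nabla'$ on $X$, rational over $K$ and invariant under $D$.

The formula $\kappa^{-1}\nabla_w\kappa(w')$ defines another $D$-invariant
connection, because the Gauss--Manin connection is flat. The difference of the two
is an invariant element of $T\otimes T^*\otimes T^*\otimes\hat F$. It vanishes,
since the Galois group over $\hat F$ contains $-1$. So $\nabla'$ is unique, and
hence defined over $\CC(t,\hbar)$. Moreover \eqref{eq:kappa} gives
\begin{equation}\label{eq:cubic}
 \nabla'_ww'=\pm\hbar^{-1}\,\overline{\nabla_w\bigl(dh(w')\bigr)}+O(1)
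 \qquad(w,w'\in T).
\end{equation}

The polar divisor of $\nabla'$ is invariant under $D$, so it is empty by
Proposition~\ref{prop:div}. If $w$ and $w'$ are regular vector fields on $X$, the
coefficient of $\hbar^{-1}$ in \eqref{eq:cubic} is therefore regular on $X$ for
general $t$. But this coefficient is the derivative of the period matrix $\tau$
along $dh(w)$, applied to $dh(w')$.

Take a general curve in the nodal hypersurface of Proposition~\ref{prop:mon}, and
a point of $X$ given by a line bundle on it. Near this point $h$ is smooth. By
Lemma~\ref{lem:spec}, the tangent bundle of $B$ and the vertical tangent bundle are
identified there with the bundle $H^0(\Sigma,\omega)$ and its dual. Let $b=0$ be a
local equation of the hypersurface. By the Picard--Lefschetz formula, in a frame of
normalized forms we have
\[
 \tau=\frac{N\log b}{2\pi i}E_{11}+(\text{holomorphic}),\qquad N\ne0,
\]
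where $E_{11}$ is the matrix unit. Since $X$ is affine, $w$ and $w'$ can take any
values at our point. So the coefficient in \eqref{eq:cubic} has a pole along $b=0$
for suitable $w$ and $w'$. This contradiction proves $\Gamma_2=G_2$.

Finally let $r>2$. For $l\ge3$ the bracket $\{S^3,S^l\}$ is a non-zero submodule
of $S^{l+1}$, so it equals $S^{l+1}$. Hence $S^3$ is the abelianization of the
nilpotent algebra $S^3\oplus\dots\oplus S^{r+1}$, and no proper subalgebra projects
onto it. Since $\Gamma_r$ projects onto $G_2$, we get $\Gamma_r=G_r$.
\end{proof}

\section{Irreducibility}
A \textsl{solution} of \eqref{eq:S} in a differential field $\Omega\supset\CC(t)$
is a point $u\in X(\Omega)$ with $u'=V(u)$. We call it \textsl{generic} if
$\trdeg_{\CC(t)}\CC(t)(u)=2d$. In the absence of rational first integrals, every
solution through a point outside a countable union of proper subvarieties is
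generic \cite{Bo}.

\begin{thm}\label{thm:min}
Under the assumptions of Theorem~\ref{thm:main}, let $u\in X(\Omega)$ be a generic
solution. Let $\CC(t)\subset K\subset\Omega$ be any intermediate differential
field. Then $\trdeg_KK(u)$ is $0$ or $2d$.
\end{thm}
\begin{proof}
We may assume that $K$ and $\Omega$ are algebraically closed, and we identify
$\CC(t)(u)$ with $F$. Let $Z$ be the Zariski closure of $u$ over $K$, and suppose
$0<\dim Z<2d$. The point $u$ is smooth on $Z$. The ideals
$I\subset\mathfrak n\subset\Omega[X]$ of $Z$ and $u$ are differential ideals. So
\[
 I_r:=(I+\mathfrak n^{r+1})/\mathfrak n^{r+1}
 \subset\mathfrak n/\mathfrak n^{r+1}
\]
is a differential submodule. The module on the right is defined over $F$. It is
associated with $R_r$ and the $G_r$-module $\mathcal E$ of $r$-jets of functions
vanishing at the origin.

Let $W_r$ be the Zariski closure over $F$ of the point $I_r$ of the Grassmannian.
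The coefficients of a finite set of equations of $Z$ generate a field of definition
of every $I_r$ over $F$. Hence $\dim W_r$ is bounded independently of $r$.

On the other hand $W_r$ is invariant under the derivation. Consider its inverse
image in $R_r\times\operatorname{Gr}(\mathcal E)$, where the derivation acts on the
first factor only. By Theorem~\ref{thm:main} the ring $F[R_r]$ is differentially
simple with constants $\CC$. So this inverse image is $R_r\times W'$ for a
$G_r$-stable subvariety $W'$ (cf.~\cite[\S1.4]{PS}). Thus $\dim W_r$ is at least
the dimension of the $G_r$-orbit of $I_r$.

Choose $y\in I$ with $dy(u)\ne0$ and take it as a formal Darboux coordinate. As $f$
runs through $\mathfrak n^2$, the bracket $\{f,y\}$ takes every value in
$\mathfrak n/\mathfrak n^{r+1}$. So the orbit has dimension at least
$\dim\mathfrak n/(I+\mathfrak n^{r+1})\ge r$. This is a contradiction for large $r$.
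\end{proof}

Kolchin's strongly normal extensions \cite{Ko} include the Picard--Vessiot
extensions and the extensions by abelian functions. The next statement therefore
contains irreducibility in the sense of \cite{Ni} and \cite{Um}.

\begin{cor}\label{cor:irr}
Under the assumptions of Theorem~\ref{thm:main}, let
$\CC(t)=K_0\subset K_1\subset\dots\subset K_N$ be differential fields. Suppose
that each $K_{i+1}/K_i$ is strongly normal or has transcendence degree less than
$2d$. Then no generic solution of \eqref{eq:S} is algebraic over $K_N$.
\end{cor}
\begin{proof}
Otherwise Theorem~\ref{thm:min} gives an $i$ such that $u$ has transcendence degree
$2d$ over $K_i$ and $0$ over $K_{i+1}$. Then $K_{i+1}/K_i$ is strongly normal. Let
$K'$ be a copy of $K_{i+1}$ which is algebraically independent of it over $K_i$.
The degree of $u$ over $K'$ is still $2d$, and by strong normality $K_{i+1}K'$ is
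generated over $K'$ by finitely many constants. Adjoining them one at a time, we
reach a differential field over which $u$ has degree $2d-1\ge1$. This contradicts
Theorem~\ref{thm:min}.
\end{proof}

\begin{exmp}\label{ex}
The following types are basic and indivisible, and $X$ is not empty by \cite{CB}.
All their poles are essential, so Theorems~\ref{thm:main} and \ref{thm:min} apply.
Here $k\ge4$ and $m,n\ge2$.

\smallskip
\begin{center}
\begin{tabular}{|l|l|c|}\hline
 system & spectral type & $2d$\\ \hline
 Garnier & $(1,1)$, $k$ times & $2k-6$\\ \hline
 Schlesinger & $(1^n)$, $k$ times & $(k-2)n^2-kn+2$\\ \hline
 Fuji--Suzuki--Tsuda & $(n-1,1),(n-1,1),(1^n),(1^n)$ & $2n-2$\\ \hline
 Sasano & $(2m-1,1),(m,m),(m,m),(1^{2m})$ & $2m$\\ \hline
 matrix Painlev\'e VI & $(m,m)$, $3$ times, and $(m,m-1,1)$ & $2m$\\ \hline
\end{tabular}
\end{center}

\smallskip\noindent
They include all four systems of order four in \cite{Sa}. In contrast, the type
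$411,411,411,33$ has four non-scalar residues and $d=1$, but it reduces to
$111,111,111,3$. Its deformation equation has only constant solutions.
\end{exmp}

\begin{rem}
{\rm i)} For $d=1$ the results of \cite{Wa} and \cite{CL} are more precise than
ours, since they also treat special exponents. The new cases are those with $d\ge2$.

{\rm ii)} We make no claim about divisible types or special exponents. Nor do we
decide whether non-generic solutions exist, although Proposition~\ref{prop:div}
excludes those of transcendence degree $2d-1$.
\end{rem}

\end{document}
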